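\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\Fq{\mathbb F_q}
\def\Gm{\mathbb G_m}
\def\OS{\mathcal O_S^\times}
\def\alg{\mathrm{alg}}
\def\sep{\mathrm{sep}}
\def\id{\operatorname{id}}
\def\ind{\operatorname{ind}}

\begin{document}

\title[Mordell-Lang without Frobenius invariance]{Deciding Mordell-Lang in positive characteristic\\ without Frobenius invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bell, Ghioca and Moosa determine $X\cap\Gamma$ effectively when $X$ is a subvariety of a commutative algebraic group over a finite field and $\Gamma$ is a finitely generated module over the Frobenius. Both the invariance of $\Gamma$ and the isotriviality of the group are removed here, and an explicit parametrisation of $X\cap\Gamma$ by linear recurrence sequences is computed. For each group an algorithm is shown to exist using classical diophantine approximation. A single algorithm for all groups is deduced from the recent effective form of Vojta's inequality. As an application, the first-order theory of $(K^{\alg},+,\cdot,\Gamma)$ is shown to be decidable whenever $\Gamma$ is a finitely generated subgroup of a commutative algebraic group over a function field $K$ of positive characteristic.
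\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent
Given a commutative algebraic group $G$, a closed subvariety $X$, and a finitely generated subgroup $\Gamma$, the Mordell-Lang problem asks what $X\cap\Gamma$ looks like. For semiabelian varieties in characteristic zero the answer, due to Faltings and Vojta, is a finite union of cosets. In characteristic $p$ the Frobenius produces other infinite sets, such as the solutions $(t^{p^n},(1-t)^{p^n})$ of $x+y=1$. Hrushovski~\cite{Hr} traced all such sets back to varieties over finite fields, and Moosa and Scanlon~\cite{MS} described them when $G$ is itself over a finite field and $\Gamma$ is Frobenius invariant.

None of these theorems tells us whether a given intersection is empty. For tori in characteristic $p$ that was settled in~\cite{AB,DM}. The closest predecessor of this paper is the following.

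\begin{theorem}[{Bell-Ghioca-Moosa~\cite[Theorem~A]{BGM}}]\label{bgm}
If $G$ is a commutative algebraic group over $\Fq$ with Frobenius endomorphism $F$, and $\Gamma\leq G$ is a finitely generated $\Z[F]$-module, then for any closed $X\subseteq G$ one can construct a finite automaton recognising $X\cap\Gamma$.
\end{theorem}

Invariance under $F$ is automatic for split tori, but in general it is a strong assumption. No infinite cyclic subgroup of an ordinary elliptic curve is invariant under a power of $F$. Descriptions of $X\cap\Gamma$ without invariance were found by Ghioca~\cite{Gh}, Ghioca and Yang~\cite{GY}, and Xie and Yang~\cite{XY}, and they are ineffective. There is a reason for this. As we show in Section~\ref{sect-skolem}, the emptiness problem then contains Skolem's problem for all simple recurrences whose roots are the Frobenius eigenvalues of an abelian variety.

We remove both hypotheses from Theorem~\ref{bgm}. Call a subgroup $\Gamma\leq G$ \emph{admissible} if
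$$\Gamma=\Delta+\varphi(M),$$
where $\Delta$ is a finitely generated group, $M$ is a finitely generated $\Z[F]$-submodule of a commutative algebraic group $G_0$ over a finite field, and $\varphi:G_0\to G$ is a homomorphism of algebraic groups. Such a group is presented by $\varphi$ and generators for $\Delta$ and $M$. The groups of Theorem~\ref{bgm} are admissible, and so is every finitely generated group.

\begin{mainthm}\label{A}
Let $G$ be any commutative algebraic group in characteristic $p>0$, let $X\subseteq G$ be a closed subvariety, and let $\Gamma\leq G$ be admissible. From presentations of these, one can compute an expression for $X\cap\Gamma$ as a finite union of sets
$$u_1(\N)+\cdots+u_k(\N)+\Lambda,$$
where $\Lambda\leq\Gamma$ and the $u_i:\N\to\Gamma$ are recurrence sequences. In particular, one can decide whether $X\cap\Gamma$ is empty. More precisely:
\begin{itemize}
\item[(i)] For each $G$ there is an algorithm that does this for all $X$ and $\Gamma$ in all powers of $G$, over all extension fields.
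\item[(ii)] By the effective Vojta inequality (Fact~\ref{vojta}), one algorithm does this for all $p$ and all $G$.
\end{itemize}
\end{mainthm}

When $\Gamma$ is finitely generated, each $u_i$ is given by a monic linear recurrence over $\Z$ with initial values, and $\Lambda$ is given by generators. In general the output is the image of a \emph{recurrence set} in the sense of Definition~\ref{recset}.

The two parts have different standing. Part~(ii) contains the effectivity asserted by Theorem~\ref{bgm}. It rests on OpenAI's effective truncated Vojta theorem, which was used in~\cite{Sk1} to decide Skolem's problem (see also~\cite{Sk2}). That theorem is very recent and we cite it only through~\cite{Sk1}, so we spell out in Fact~\ref{vojta} the form we assume. Part~(i) does not use it. On the other hand, the algorithm of part~(i) involves two integers, depending on $G$, whose existence we prove without finding them. The next two results hold in both senses: for each $G$ without Fact~\ref{vojta}, and uniformly with it.

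\begin{corollary}\label{cor}
If $\Gamma$ is finitely generated, then one can decide whether $X\cap\Gamma$ is infinite, and whether it contains a coset of an infinite subgroup.
\end{corollary}

Taking $\Gamma=G(K)$, the three questions about $X(K)$ decided in~\cite[Corollary~1.2]{BGM} are thus decidable for every abelian variety $G$ over a function field $K$ of positive characteristic, once generators of $G(K)$ are supplied. In fact, so is every first-order question about $\Gamma$.

\begin{mainthm}\label{B}
Let $G$ be a commutative algebraic group over a finitely generated field $K$ of positive characteristic, and let $\Gamma\leq G(K)$ be finitely generated. Then the theory of $(K^{\alg},+,\cdot,\Gamma)$, with constants for the elements of $K^{\alg}$, is decidable.
\end{mainthm}

For example, one can decide whether two subvarieties have the same points in $\Gamma$, or whether every element of $\Gamma$ is a sum of three points of $X\cap\Gamma$.

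The proof of Theorem~\ref{A} has three steps. Hrushovski's argument yields a dichotomy in which each alternative has a checkable certificate, and this reduces us to groups over finite fields (Section~\ref{sect-dichotomy}). There we enlarge $\Gamma$ to a $\Z[F]$-module and turn the automaton of~\cite{BGM} into a parametrisation (Section~\ref{sect-isotrivial}). Cutting back down to $\Gamma$ leads to unit equations in characteristic zero, with an unbounded number of terms (Section~\ref{sect-rec}). The idea of enlarging and then cutting down comes from~\cite{Gh,GY,XY}, and Lemma~\ref{solve} is an effective counterpart of the proof of~\cite[Proposition~2.6]{XY}.

\subsection*{Conventions}
We have $0\in\N$. Varieties in characteristic $p$ are reduced, quasi-projective, given by equations, and identified with their points in a computable algebraically closed field $\Omega$ of infinite transcendence degree. Kernels are taken on points. We use freely the standard algorithms for images, closures, irreducible components, membership in finitely generated fields, and $S$-unit groups. To find something \emph{by search} is to enumerate candidates until a decidable test succeeds.

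\section{Recurrence sets}\label{sect-rec}

\subsection{Unit equations}
Let $L$ be a number field, $S$ a finite set of places including the archimedean ones, and $h$ the absolute logarithmic height. Given $a_i\in L^\times$, a solution of
\begin{equation}\label{unit}
a_1x_1+\cdots+a_nx_n=1,\qquad x_i\in\OS,
\end{equation}
is \emph{nondegenerate} if no nonempty subsum of the left side vanishes. We need to list these solutions, and we have two ways of doing so. The first is proved in Appendix~\ref{app}.

\begin{proposition}\label{kappa}
For each $(L,S)$ there is a computable function $\kappa$ such that all nondegenerate solutions of~\eqref{unit} satisfy $\max_i h(x_i)\leq\kappa(n)(1+\max_i h(a_i))$.
\end{proposition}

The second is uniform in $(L,S)$.

\begin{fact}[Effective Vojta inequality; OpenAI~\cite{OAI}, see~\cite{Sk1}]\label{vojta}
Suppose we are given a smooth projective geometrically irreducible variety $V$ over a number field $L$, a simple normal crossings divisor $D$, an ample divisor $H$, an integral model with height functions, and a rational $\epsilon>0$. Then one can compute a proper closed $Z\subset V$ and a constant $C$ such that
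$$h_{K_V+D}(x)\leq N^{(1)}_D(x)+\epsilon h_H(x)+C\qquad\text{for all }x\in V(L)\setminus Z.$$
Here $[L:\mathbb Q]N_D^{(1)}(x)$ is the sum of $\log N\mathfrak p$ over the primes at which $x$ meets $D$.
\end{fact}

\begin{corollary}\label{uniform}
One algorithm lists the nondegenerate solutions of~\eqref{unit} for all $L$ and $S$.
\end{corollary}

\begin{proof}
The deduction is standard. By induction on dimension we compute, for a closed $Y\subseteq\Gm^n$, finitely many cosets of subtori that lie in $Y$ and cover $Y\cap(\OS)^n$. We may enlarge $L$ and $S$, so assume $Y$ geometrically irreducible and of positive dimension. If its stabiliser is infinite, divide by the identity component and use induction.

Otherwise $Y$ is of logarithmic general type~\cite[\S5]{Vo}. Compute a resolution $V$ of its closure in which the preimage $D$ of the boundary has simple normal crossings. Then $K_V+D$ is big, so we can find $\epsilon$ and $C'$ with $h_{K_V+D}\geq2\epsilon h_H-C'$ off an explicit divisor. Outside an explicit proper closed set, the points of $Y\cap(\OS)^n$ lift to $V(L)$. Since $V\setminus D\to Y$ is proper, the lifts meet $D$ only at an explicit finite set of primes. Fact~\ref{vojta} now bounds their height outside a computable proper closed set. Add the points of bounded height to that set and apply induction.

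Finally, by independence of characters, every point on a positive-dimensional coset inside the hyperplane~\eqref{unit} is degenerate. So the nondegenerate solutions are among the zero-dimensional cosets found.
\end{proof}

From now on our algorithms may call a routine that lists the nondegenerate solutions of~\eqref{unit} for $(L,S)$. The two parts of Theorem~\ref{A} differ only in which routine is supplied.

\subsection{Sums of recurrences}
An \emph{$S$-recurrence} is a sequence $\N\to\Z^r$ annihilated by a monic squarefree polynomial in $\Z[T]$ whose roots all lie in $\OS$. Its coordinates have the form $\sum_jc_j\alpha_j^n$ with $c_j\in L$ and $\alpha_j\in\OS$. These sequences include the constants, and they are effectively closed under sums, linear maps, and substitutions $n\mapsto b+en$ with $b,e\in\N$.

\begin{lemma}\label{thin}
If $u_1,\dots,u_k:\N\to\Z$ are $S$-recurrences, then $u_1(\N)+\cdots+u_k(\N)$ has density zero in $\Z$.
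\end{lemma}

\begin{proof}
A nonzero element $z$ is a sum $\sum c_jx_j$ with fixed $c_j$ and with $x_j\in\OS$. Discard a maximal vanishing subsum and divide by $z$. If $|z|\leq T$, Proposition~\ref{kappa} bounds the heights of the remaining $x_j$ by $O(\log T)$. There are only $O((\log T)^{|S|})$ such units.
\end{proof}

A \emph{box} is a set $\mathbf b+\N\mathbf e_1+\cdots+\N\mathbf e_t$, where $t\geq0$, all vectors are in $\N^k$, and the $\mathbf e_j$ have pairwise disjoint supports.

\begin{lemma}\label{solve}
Given $S$-recurrences $u_1,\dots,u_k:\N\to\Z^r$ and $\Lambda\leq\Z^r$, one can write $\{\mathbf n\in\N^k:\sum_iu_i(n_i)\in\Lambda\}$ effectively as a finite union of boxes.
\end{lemma}

\begin{proof}
Membership in $\Lambda$ is a conjunction of linear equations and congruences. Each $u_i$ is eventually periodic modulo any integer, effectively. So we can remove the congruences by splitting into finitely many cases, in each of which every $n_i$ is fixed or is replaced by $b_i+en_i$. These substitutions take boxes to boxes.

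Each equation reads $\sum_{i,j}c_{ij}\alpha_j^{n_i}=0$, where we omit the terms with $c_{ij}=0$. At a solution, the terms can be partitioned into minimal vanishing subsums. Dividing such a subsum by one of its terms gives a nondegenerate solution of a unit equation, and we can list those. Conversely, if for some partition the ratios in each part take listed values, the equation holds. We are thus left with finitely many systems of conditions $\alpha^{n_i}=\eta\beta^{n_{i'}}$, with $\alpha,\beta,\eta\in\OS$. In terms of generators of $\OS$, these are congruences and linear equations, each in at most two unknowns. Remove the congruences as before.

Join $i$ and $i'$ when some equation involves both $n_i$ and $n_{i'}$ with nonzero coefficient. The solution set is a product over the connected components $I$ of this graph. In a component one unknown determines the others, so the rational solutions form the empty set, a point, or a line. A line meets $\N^I$ in a computable set which is finite or of the form $\mathbf b+\N\mathbf e$.
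\end{proof}

\begin{definition}\label{recset}
Let $U$ be a commutative algebraic group over $\Fq$ and $M\leq U$ a finitely generated $\Z[F]$-module. A \emph{recurrence} in $\Z^r\times M$ is a sequence $u=(u',u'')$ where $u'$ is an $S$-recurrence and $u''$ satisfies a monic linear recurrence over $\Z[F]$. A \emph{recurrence set} is a finite union of sets
$$u_1(\N)+\cdots+u_k(\N)+\big(\Lambda\times(H\cap M)\big),$$
where the $u_i$ are recurrences, $\Lambda\leq\Z^r$, and $H\leq U$ is an algebraic subgroup.
\end{definition}

By Cayley-Hamilton, recurrences too are effectively closed under sums and under $n\mapsto b+en$. A reader interested only in finitely generated groups may take $U=M=0$ throughout.

\begin{proposition}\label{preimage}
If $\iota:\Z^{r'}\to\Z^r$ is affine, then images and preimages of recurrence sets under $\iota\times\id_M$ are recurrence sets, effectively.
\end{proposition}

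\begin{proof}
Images are clear. For preimages we may assume that $\iota$ is linear and consider a single set as displayed in Definition~\ref{recset}. Put $\Lambda':=\iota(\Z^{r'})+\Lambda$. Only those $\mathbf n$ with $\sum u_i'(n_i)\in\Lambda'$ contribute, and Lemma~\ref{solve} expresses them as a union of boxes. On one box, disjointness of supports lets us write
$$\sum_iu_i(n_i)=v_0+v_1(m_1)+\cdots+v_t(m_t),\qquad m_1,\dots,m_t\in\N,$$
with $v_0$ constant and the other $v_j$ recurrences vanishing at $0$. The first components of $v_0$ and of all the $v_j(m)$ then lie in $\Lambda'$. As $\Lambda'$ is free, we can compute a homomorphism $\lambda:\Lambda'\to\Z^{r'}$ with $\iota\lambda\equiv\id$ modulo $\Lambda$. The contribution of this box to the preimage is
$$(\lambda\times\id)\big(v_0+v_1(\N)+\cdots+v_t(\N)\big)+\big(\iota^{-1}(\Lambda)\times(H\cap M)\big),$$
which is a recurrence set.
\end{proof}

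\section{Arbitrary subgroups of isotrivial groups}\label{sect-isotrivial}

\subsection{Relations}
We first have to compute the relations among given points.

\begin{lemma}\label{relations}
Given a semiabelian variety $A$, an algebraic subgroup $H$, a point $a\in A$, and a homomorphism $\gamma:\Z^r\to A$, one can compute $\gamma^{-1}(a+H)$.
\end{lemma}

\begin{proof}
Find by search a homomorphism to a semiabelian variety with kernel $H$. Composing with it, and adjoining $a$ as a further generator, reduces us to computing $\ker\gamma$. Let everything be defined over a finitely generated field $K$.

Enumerate $\ker\gamma$. At stage $t$, let $N$ be the subgroup generated so far and $N'$ its saturation. Choose $C$ with $\Z^r=N'\oplus C$, keeping the previous choice if $N$ has not changed. Let $\ell$ be the $t$-th prime. Test whether $A(K)[\ell]=0$ and $\gamma(c)\notin\ell A(K)$ for all $c\in C\setminus\ell C$. This is decidable, since $C/\ell C$ and the fibres of $[\ell]$ are finite.

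If the test succeeds, every element of $C\cap\ker\gamma$ is $\ell$ times another such element, so $C\cap\ker\gamma=0$. Comparing ranks gives $N\leq\ker\gamma\leq N'$, and a finite check finishes the computation.

The test does succeed eventually. From some stage on $N=\ker\gamma$, and $\gamma$ is injective on $C$. The division hull of $\gamma(C)$ in $A(K)$ is finitely generated, by the Lang-N\'eron theorem and the finite generation of the units of a normal finitely generated $\mathbb F_p$-algebra. So every large $\ell$ works.
\end{proof}

\subsection{From automata to parametrisations}
For a word $w=x_0\cdots x_n$ whose letters are points of a group over $\Fq$, write $[w]_d:=\sum_iF^{di}x_i$. Here is what we use from~\cite{BGM}.

\begin{fact}\label{automata}
Let $G$ be a commutative algebraic group over $\Fq$ and $N\leq G$ a finitely generated $\Z[F]$-module.
\begin{itemize}
\item[(a)] For closed $X\subseteq G$, the set $X\cap N$ is a finite union of sets $O+(H\cap N)$, where $H$ is an algebraic subgroup and $O=a_0+\sum_{i=1}^k\{F^{\delta_in}a_i:n\in\N\}$ is contained in $N$, with $a_i\in G$ and $\delta_i\geq1$.
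\item[(b)] One can compute $d_0\geq1$ with the following property. Given a positive multiple $d$ of $d_0$ and a finite subset of $N$, one can compute a finite $\Sigma\subseteq N$, containing that subset and $0$, with $[\Sigma^*]_d=N$. Given also a closed $Y\subseteq G^j$ with $j\leq3$, one can compute an automaton accepting exactly the $w\in(\Sigma^j)^*$ with $[w]_d\in Y$.
\end{itemize}
\end{fact}

Part~(a) is~\cite[Theorem~B]{BGM}, due to~\cite{MS} in the semiabelian case. For~(b), add the finite subset to the generators, form the weak spanning set of~\cite[Proposition~4.2]{BGM}, and apply~\cite[\S6]{BGM} to $G$, $G^2$ and $G^3$.

Put $C_d(b):=\{\sum_{j<n}F^{dj}b:n\in\N\}$.

\begin{lemma}\label{fsets}
Let $A$ be semiabelian and $U$ commutative of finite exponent, both over $\Fq$. Let $M_0\leq A$ and $M\leq U$ be finitely generated $\Z[F]$-modules, and put $N:=M_0\times M$. Given a closed $X\subseteq A\times U$, one can write $X\cap N$ effectively as a finite union of sets
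$$b_0+C_d(b_1)+\cdots+C_d(b_k)+\big((H_0\cap M_0)\times(H\cap M)\big)$$
with $b_i\in N$ and algebraic subgroups $H_0\leq A$ and $H\leq U$.
\end{lemma}

\begin{proof}
We first show that such an expression exists with $d$ a multiple of $d_0$. In Fact~\ref{automata}(a), splitting the exponents into residue classes makes all the $\delta_i$ equal to one such $d$. Then $O=b_0+\sum_{i\geq1}C_d(b_i)$, where $b_0:=\sum_{i\geq0}a_i$ and $b_i:=F^da_i-a_i$. These lie in $N$ because $O\subseteq N$. Next, if $eU=0$ and $H'\leq A\times U$ is connected, then a dimension count shows that $H'$ is the product of $eH'\leq A$ and the identity component of $H'[e]$, which lies in $U$. So every algebraic subgroup has a product subgroup of finite index, and existence follows.

It now suffices to test a proposed expression, since we can then find a correct one by search. Take $\Sigma$ as in Fact~\ref{automata}(b), containing all the proposed $b_i$. Say that $Z\subseteq N$ is \emph{recognised} if we have an automaton for $\{w\in\Sigma^*:[w]_d\in Z\}$. The sets $X\cap N$, $\{b_0\}$ and $(H_0\times H)\cap N$ are recognised. We also have automata for the diagonal and for the graph of addition, and appending zeros does not change the value of a word. By the closure properties of regular languages, $[\mathcal L]_d$ is therefore recognised for every regular $\mathcal L$, and so are sums and unions of recognised sets. As $C_d(b)=[b^*]_d$, both sides of the proposed equality are recognised. Equality of regular languages is decidable.
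\end{proof}

\subsection{Cutting down}
Call $L$ a \emph{Frobenius field} for a commutative algebraic group $G$ if, whenever an abelian variety over a finite field is a quotient over $\Omega$ of an algebraic subgroup of $G$, each of its Frobenius eigenvalues has a positive power in $L$. From here until the appendix, $S$ consists of the places of $L$ above $p$ and $\infty$.

For each $G$, one number field is a Frobenius field for all powers of $G$. Indeed, the simple factors of the abelian varieties in question are isogenous to factors of the maximal abelian quotient of $G^\circ$, so they fall into finitely many isogeny classes. Moreover, abelian varieties over finite fields that are isogenous over $\Omega$ are isogenous over a finite field.

Let $A$ be semiabelian over $\Fq$, and enlarge $q$ so that its torus splits. The minimal polynomial $\chi_0$ of $F$ on the abelian quotient is squarefree, with roots of modulus $\sqrt q$. Hence $\chi:=(T-q)\chi_0$ is monic and squarefree, its roots have modulus greater than $1$, and $\chi(F)=0$ on $A$. If $L$ is a Frobenius field for $A$, then after a further enlargement of $q$ these roots lie in $\OS$. Such $q$ and $\chi$ can be found by search. Enlarging $q$ is harmless, as a finitely generated $\Z[F]$-module has explicit generators over $\Z[F^j]$.

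\begin{proposition}\label{isotrivial}
Let $A,U,M,X$ be as in Lemma~\ref{fsets}, with $L$ a Frobenius field for $A$. For any affine map $\gamma:\Z^r\to A$, the set $(\gamma\times\id_M)^{-1}(X)$ is a recurrence set, effectively.
\end{proposition}

\begin{proof}
Take $\chi$ as above and let $P:=(\Z[T]/\chi)^{r+1}$, a free abelian group of finite rank. Factor $\gamma$ as $\tilde\gamma\iota$, where $\iota:\Z^r\to P$ is affine and $\tilde\gamma:P\to A$ is $\Z[T]$-linear, with $T$ acting as $F$. Apply Lemma~\ref{fsets} with $M_0:=\tilde\gamma(P)$, and lift the $b_i$ to $P\times M$. For $b\in P$, the sequence $n\mapsto\sum_{j<n}T^{dj}b$ is an $S$-recurrence: its roots are $1$ and the $d$-th powers of the roots of $\chi$, none of which equals $1$. Lemma~\ref{relations} computes each $\tilde\gamma^{-1}(H_0)$. So we have $(\tilde\gamma\times\id)^{-1}(X)$ as a recurrence set, and Proposition~\ref{preimage} applies.
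\end{proof}

\section{A dichotomy with certificates}\label{sect-dichotomy}

\noindent
We need Hrushovski's theorem in the form in which it is proved in~\cite[\S6]{Hr}; see also~\cite{BBP}. In that proof the group $\Gamma$ serves only to produce a translate of $X$ satisfying the hypothesis below.

\begin{fact}[Hrushovski]\label{udi}
Let $\mathcal U$ be a sufficiently saturated separably closed field of finite nonzero degree of imperfection, and let $k:=\bigcap_n\mathcal U^{p^n}$. Let $A$ be a semiabelian variety over $\mathcal U$ and $A^\sharp:=\bigcap_np^nA(\mathcal U)$. Suppose that $X\subseteq A$ is closed and irreducible, and that $X\cap A^\sharp$ is Zariski dense in $X$. Then, over $\mathcal U^{\alg}$, the variety $X$ is a translate of $f^{-1}(X_0)$, where $f$ is a homomorphism from a semiabelian subvariety of $A$ onto a semiabelian variety over $k$, and $X_0$ is a subvariety over $k$.
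\end{fact}

Let $A$ be any semiabelian variety, $U$ a commutative algebraic group of finite exponent over $\Fq$, and $X\subseteq A\times U$ closed and irreducible. We say that $X$ \emph{descends} if there are $a\in A$, a semiabelian subvariety $A_1\leq A$, and a homomorphism $f$ from $A_1$ onto a semiabelian variety $A_0$ over a finite field, such that $X\subseteq(a+A_1)\times U$ and $\ker f\times\{0\}$ stabilises $X$. As $f\times\id$ is open and surjective, we then have
\begin{equation}\label{descent}
X=(a,0)+(f\times\id)^{-1}(X_0)
\end{equation}
for a closed $X_0\subseteq A_0\times U$ over $\Omega$.

Let $K\supseteq\Fq$ be an infinite finitely generated field of definition for $A$ and $X$, and put
$$E_n:=p^nA(K^{\sep})\times F^nU(K^{\sep}).$$

\begin{proposition}\label{dichotomy}
Either $X$ descends, or for some $n$ no coset of $E_n$ in $(A\times U)(K^{\sep})$ meets $X$ in a Zariski dense set.
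\end{proposition}

\begin{proof}
Suppose the second alternative fails. Let $\mathcal U$ be a sufficiently saturated elementary extension of $K^{\sep}$, and interpret $E_n$ there. For each $n$ and $d$, it is a first-order condition on $g$ that every form of degree $d$ vanishing on $X\cap(g+E_n)$ vanishes on $X$. These conditions are finitely satisfiable, because the $E_n$ decrease. Let $g$ satisfy them all. By saturation again, $X-g$ has dense intersection with $\bigcap_nE_n=A^\sharp\times U(k)$.

Having finite exponent, $U$ is affine. Embed it as a closed subvariety of $\mathbb A^j$ over $\mathbb F_p^{\alg}$, translating the embedding so that $X':=(X-g)\cap(A\times\Gm^j)$ is nonempty. Since $\Gm^\sharp=k^\times$, Fact~\ref{udi} applies to $X'$ in $A\times\Gm^j$. So $X'$ lies in a coset of a semiabelian subvariety $B$ and is stabilised by the kernel of some $f':B\to B_0$, with $B_0$ over $k$.

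Write $\pi_1,\pi_2$ for the two projections on $B$. Put $A_1:=\pi_1(B)$ and $f'':=(f',\pi_2):B\to B_0\times\Gm^j$. Then $\ker f''=N\times\{1\}$, where $N\leq A_1$ stabilises $X'$ and hence $X$. Algebraic subgroups of a semiabelian variety over $k$ are closures of their torsion, so they are defined over $k$. Thus $A_0:=f''(B)/f''(\ker\pi_1)$ is over $k$. The induced surjection $B/\ker\pi_1\to A_0$, followed by a power of Frobenius, factors through the purely inseparable isogeny $B/\ker\pi_1\to A_1$. The resulting homomorphism on $A_1$ has kernel $N$. So $X$ descends, except that the target is over $k$ rather than over a finite field.

A separating transcendence basis of $K$ is a $p$-basis of $\mathcal U$, and so is algebraically independent over $k$. Hence $K^{\alg}$ and $k$ are linearly disjoint over $\mathbb F_p^{\alg}$. By Robinson's theorem on proper pairs of algebraically closed fields~\cite{Ro}, this makes $(K^{\alg},\mathbb F_p^{\alg})\subseteq(\mathcal U^{\alg},k)$ an elementary extension. The existence of $a,A_1,A_0,f$ of a given complexity, with $A_0$ over the smaller field, is a first-order statement about the pair with parameters in $K$. So $X$ descends.
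\end{proof}

\section{An algorithm determining $X\cap\Gamma$}

\begin{theorem}\label{main}
Let $A$ be a semiabelian variety with Frobenius field $L$, and $\gamma:\Z^r\to A$ a homomorphism. Let $U$ be a commutative algebraic group of finite exponent over $\Fq$, and $M\leq U$ a finitely generated $\Z[F]$-module. For every closed $X\subseteq A\times U$, the set $(\gamma\times\id_M)^{-1}(X)$ is a recurrence set, effectively.
\end{theorem}

\begin{proof}
We use recursion on $\dim X$, and may assume $X$ nonempty and irreducible. Choose $K$ as in Section~\ref{sect-dichotomy}, containing also the coordinates of all the generators. Since $U$ has finite exponent, for each $n$ we can compute a finite $R_n\subseteq(A\times U)(K)$ with $\gamma(\Z^r)\times M\subseteq R_n+E_n$. Run two searches in parallel:
\begin{itemize}
\item[(a)] for data $a,A_1,A_0,f,X_0$ witnessing~\eqref{descent};
\item[(b)] for $n$ and a closed $Y\subsetneq X$ over $K^{\sep}$ with $X\cap(R_n+E_n)\subseteq Y$.
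\end{itemize}
The test in~(a) is a computation in $\Omega$. The test in~(b) is a sentence about $K^{\sep}$ with parameters, and such sentences are decidable. Indeed, the theory of separably closed fields with a named finite $p$-basis is recursively axiomatised and model complete~\cite{Er}, so it becomes complete when the computable atomic diagram of $K^{\sep}$ is added. By Proposition~\ref{dichotomy}, one of the searches succeeds.

If (b) succeeds, replace $X$ by $Y$. If (a) succeeds, compute $\gamma^{-1}(a+A_1)$ by Lemma~\ref{relations}. If this is empty we are done. Otherwise it is the image of an affine map $\iota:\Z^{r'}\to\Z^r$. Define $\gamma_0:\Z^{r'}\to A_0$ by $\gamma_0(z):=f(\gamma\iota(z)-a)$. By~\eqref{descent},
$$(\gamma\times\id)^{-1}(X)=(\iota\times\id)\big((\gamma_0\times\id)^{-1}(X_0)\big).$$
After enlarging $q$, both $A_0$ and $U$ are over $\Fq$, and $L$ is a Frobenius field for $A_0$. Propositions~\ref{isotrivial} and~\ref{preimage} compute the right side.
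\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
For a commutative algebraic group $G$, some multiple $eG$ is semiabelian, because $G^\circ$ is an extension of a semiabelian variety by a unipotent group, and the latter has finite exponent. A connected commutative group is semiabelian exactly when $[p]$ is surjective, so $e$ can be found by search.

Apply this first to $G_0$. Enlarging $q$, we find $e$ and a monic $\chi\in\Z[T]$ with $e\chi(F)=0$ on $G_0$. If the $g_i$ generate $M$, then $M$ is the sum of $\chi(F)M$ and the group generated by the $F^jg_i$ with $j<\deg\chi$. Absorbing the image of that group into $\Delta$, we may replace $M$ by $\chi(F)M$ and $G_0$ by $U:=G_0[e]$.

Let $\gamma:\Z^r\to G$ have image $\Delta$, and let $X'$ be the preimage of $X$ under the map $G\times U\to G$, $(g,u)\mapsto g+\varphi(u)$. Then $X\cap\Gamma$ is the image of $(\gamma\times\id_M)^{-1}(X')$. Choose $e'$ with $A:=e'G$ semiabelian. On a class $b+e'\Z^r$ this preimage is computed by Theorem~\ref{main}, applied to $e'\gamma$ and $(X'-(\gamma(b),0))\cap(A\times U)$.

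For~(i), fix one Frobenius field for all powers of $G$, and solve unit equations by Proposition~\ref{kappa}. For~(ii), note that $L$ enters only through the polynomial $\chi$ in Proposition~\ref{isotrivial}. Each time that proposition is called, take $L$ to be a splitting field of $\chi$ and use Corollary~\ref{uniform}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Lemma~\ref{relations}, applied to $e'\Gamma$, presents $\Gamma\otimes\mathbb Q$. A set $\sum_iu_i(\N)+\Lambda$ is finite exactly when $\Lambda$ and all the $u_i(\N)$ are finite. This means that $\Lambda$ vanishes in $\Gamma\otimes\mathbb Q$, and that only roots of unity occur in the expansions $u_i(n)=\sum_jc_{ij}\alpha_j^n$ in $\Gamma\otimes L$. Both conditions are decidable.

If some $\Lambda$ is infinite, then $X\cap\Gamma$ contains an infinite coset. If none is, Lemma~\ref{thin} shows that every homomorphism $\Gamma\to\Z$ maps $X\cap\Gamma$ to a set of density zero, which rules out an infinite coset.
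\end{proof}

\section{Deciding the first-order theory}

\noindent
We now prove Theorem~\ref{B}. Normalising projective coordinates, we regard $\Gamma$ as a set of tuples from $K$. We eliminate quantifiers twice, each time by an effective version of the argument of Casanovas and Ziegler~\cite{CZ} for small predicates.

\subsection{Quantifiers over the field}
Call a formula \emph{bounded} if it consists of quantifiers over $\Gamma$ followed by a quantifier-free formula of the field. We claim that every formula is effectively equivalent to a bounded one. Atomic formulas and Boolean combinations are clear, so consider $\exists x\,\psi(x,y)$ with $\psi$ bounded. Let $P_i(x,y,\gamma)$ be the polynomials occurring in $\psi$, and let $d\geq1$ bound their degrees in $x$. Let $\rho_i(x,y,\gamma')$ say that $P_i(\,\cdot\,,y,\gamma')$ is a nonzero polynomial with root $x$.

Fix $y$. An element $x$ satisfying some $\rho_i$, for some tuple $\gamma'$ from $\Gamma$, has degree at most $d$ over a fixed finitely generated field. So there are $x\in K^{\alg}$ satisfying none. For these, $\psi(x,y)$ is equivalent to the formula $\psi^*(y)$ obtained by replacing each $P_i=0$ with the vanishing of all its coefficients in $x$. Hence
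$$\exists x\,\psi\iff\psi^*\vee\bigvee_i\exists\gamma'\,\exists x\,(\rho_i\wedge\psi).$$
We move $\exists x$ inwards, one block of quantifiers at a time. It commutes with existential blocks. Since $\rho_i$ has at most $d$ solutions,
$$\exists x\,\big(\rho_i\wedge\forall\gamma\,\theta(x,\gamma)\big)\iff\forall\gamma_1\dots\forall\gamma_d\,\exists x\,\Big(\rho_i\wedge\bigwedge_{j=1}^d\theta(x,\gamma_j)\Big).$$
The conjunction on the right has a prenex form with as many blocks as $\theta$, so the process ends. Quantifier elimination for algebraically closed fields then removes $\exists x$, proving the claim.

\subsection{Quantifiers over the integers}
The quantifier-free part of a bounded sentence defines a Boolean combination of closed subsets of some $G^k$. Parametrise $\Gamma$ by $\Z^r$ and compute the preimages of these closed sets as in Theorem~\ref{A}. We obtain an equivalent sentence with integer variables $x_j\in\Z$ and index variables $n_i\in\N$. Its atomic formulas are equations and congruences between terms
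$$c+\sum_ja_jx_j+\sum_iu_i(n_i),$$
where $c,a_j\in\Z$ and the $u_i$ are $S$-recurrences.

Consider $\exists x\,\psi(x,y)$, where $x$ is an integer variable and $\psi$ has only index quantifiers. Let $e$ be a common multiple of the moduli in $\psi$. List the equations of $\psi$ that involve $x$ as $a_ix=t_i(y,\mathbf n)$ with $a_i>0$, where $\mathbf n$ stands for the bound variables. For fixed $y$, Lemma~\ref{thin} shows that every class $b$ modulo $e$ contains an $x$ satisfying none of these equations for any $\mathbf n$. For such $x$, the formula $\psi$ is equivalent to the formula $\psi_b(y)$ in which these equations are declared false and $x$ is replaced by $b$ in the congruences. So $\exists x\,\psi$ is equivalent to
$$\bigvee_{b\bmod e}\psi_b\ \vee\ \bigvee_i\exists\mathbf n'\,\big(a_i\mid t_i(y,\mathbf n')\ \wedge\ \psi(t_i(y,\mathbf n')/a_i,y)\big).$$
After clearing denominators, this is a formula of the same kind as $\psi$.

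Repeating this, we reach a sentence with index variables only. By Lemma~\ref{solve}, each of its atomic formulas defines a computable finite union of boxes. It is therefore a sentence of Presburger arithmetic, which is decidable. This proves Theorem~\ref{B}.\qed

\section{Skolem's problem as a Mordell-Lang problem}\label{sect-skolem}

\noindent
We show that the passage through characteristic zero is forced by the problem. Related constructions appear in~\cite{CGSZ} and~\cite[\S2]{GY}.

\begin{proposition}
Let $A\neq0$ be an abelian variety over $\Fq$, and let $u:\N\to\Z$ be a simple linear recurrence sequence whose roots are Frobenius eigenvalues of $A$. One can construct a closed subvariety $X$ and a finitely generated subgroup $\Gamma$ of some $A\times\Gm^j$ such that $X\cap\Gamma$ is in bijection with $\{n:u(n)=0\}$.
\end{proposition}

\begin{proof}
Let $P$ be a generic point of $A$. Write $\Fq(P)=\Fq(t_1,\dots,t_m)$, with all $t_i\neq0$ and $t:=t_1$ transcendental. Let $\zeta$ generate $\Fq^\times$, put $\tau:=(t_1,\dots,t_m,t+1,t+\zeta)$, and let $X$ be the locus of $(P,\tau)$ over $\Fq$.

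Suppose $(Q,\tau^N)\in X$ with $N\in\Z$. Then $(t+1)^N=t^N+1$ and $(t+\zeta)^N=t^N+\zeta$, which forces $N=q^n$ for some $n\in\N$. So $\tau^N=F^n\tau$ is a generic point of the locus of $\tau$, onto which $X$ projects birationally. Hence $Q=F^nP$. Conversely, every $F^n(P,\tau)$ lies on $X$.

The minimal polynomial of $F$ on $A$ annihilates $u$, so there is an additive map $\lambda:\Z[F]\to\Z$ with $\lambda(F^n)=u(n)$. Evaluation at $P$ is injective on $\Z[F]$. Thus $\Gamma:=(\ker\lambda)(P)\times\tau^{\Z}$ satisfies $X\cap\Gamma=\{F^n(P,\tau):u(n)=0\}$.
\end{proof}

For instance, the emptiness problem includes the question of whether two curves over $\Fq$ have equally many points over some finite extension.

\begin{remark}
Commutativity cannot be dropped from Theorem~\ref{A}. The group $\operatorname{SL}_3(\mathbb F_p[t])$ is finitely generated, and any one off-diagonal entry ranges over all of $\mathbb F_p[t]$. So the emptiness problem in its powers contains Hilbert's tenth problem for $\mathbb F_p[t]$, which is undecidable~\cite{De}.
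\end{remark}

\appendix
\section{A computable bound for unit equations}\label{app}

\noindent
We prove Proposition~\ref{kappa}, so that our results for a fixed group are independent of Fact~\ref{vojta}. The method is that of Thue, Siegel and Roth. Lemma~\ref{product} is a crude form of Faltings' product theorem, and the choice of monomials in Lemma~\ref{approx} is a toric version of the device of Vojta and Faltings~\cite{Fa}. What matters is that the number of solutions needed for a contradiction depends only on $S$.

Put $d:=[L:\mathbb Q]$ and $s:=|S|$. Absolute values extend the usual ones on $\mathbb Q$, so that $|\log|\xi|_v|\leq dh(\xi)$ for $\xi\in L^\times$. For a nonzero integer polynomial $f$, let $|f|$ be the sum of the moduli of its coefficients and $\mathrm m(f)$ its logarithmic Mahler measure. Then $\mathrm m$ is additive on products, and
$$0\leq\mathrm m(f)\leq\log|f|\leq\mathrm m(f)+\sum_j\deg_jf.$$

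\subsection{A product lemma}
Give the variables $y_1,\dots,y_N$ weights $w_j\geq Q>0$, and put $\|f\|:=\sum_jw_j\deg_jf+Q\,\mathrm m(f)$. The \emph{index} $\ind f$ at a point $\xi$ is the least weight $\sum w_j\alpha_j$ of a multi-index with $\partial^\alpha f(\xi)\neq0$.

\begin{lemma}\label{product}
Suppose $f\in\Z[y]$ is nonconstant and $\ind f\geq\sigma\|f\|$, where $0<\sigma\leq1$. Then there is a nonconstant $g\in\Z[y]$ with $g(\xi)=0$ such that $\|g\|\leq(96/\sigma)^{2^N}w_j$ for every $y_j$ occurring in $g$.
\end{lemma}

\begin{proof}
We use induction on $N$. By additivity, some nonconstant irreducible factor $g$ of $f$ has $\ind g\geq\sigma\|g\|$. Let $y_j$ be a variable of least weight $w$ in $g$. If $\ind g<2w$, then $\|g\|<2w/\sigma$ and we are done.

Otherwise $g$ and $\partial_jg$ both have index at least $b:=\sigma\|g\|/2$. Their resultant $R$ in $y_j$ is nonzero. It is a Sylvester determinant of size $\nu:=2\deg_jg-1$, and $\nu w\leq2\|g\|$. Form the Sylvester matrix using powers of $y_j-\xi_j$. The entries in the column of the $k$-th power have index at least $b-kw$, and this is at least $b/2$ for $0\leq k\leq\sigma\nu/8$. Hence $\ind R\geq\sigma^2\nu\|g\|/32$, and in particular $R$ is nonconstant. On the other hand, $\deg_iR\leq\nu\deg_ig$ and $|R|\leq(|g|\deg_jg)^\nu$, so $\|R\|\leq3\nu\|g\|$. Apply the induction hypothesis to $R$, with $\sigma^2/96$ in place of $\sigma$.
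\end{proof}

\subsection{Approximation by units}
Let $B\geq2$ and $Q\geq1$ be integers. The letter $c$ denotes a positive integer, not always the same, that is computable from $B$, $L$ and $S$. By ``$Q$ is large'' we mean $Q\geq c$. Integers $H_1,H_2,\dots$ are \emph{$Q$-spaced} if $H_1\geq Q$ and $H_{i+1}\geq QH_i$.

\begin{lemma}\label{approx}
Let $Q$ be large, $m:=s+1$, $v\in S$, and let $H_1,\dots,H_m$ be $Q$-spaced. For each $i$, suppose given $1\leq n_i\leq B$, points $x_i\in(\OS)^{n_i}$ and $z_i\in(\mathbb C_v^\times)^{n_i}$, and a nonzero integer polynomial $R_i$ of degree at most $B$, such that
$$h(x_{ij})\leq BH_i,\quad\log|R_i|\leq BH_i/Q,\quad R_i(z_i)=0,\quad|x_{ij}/z_{ij}-1|_v\leq e^{-H_i/B}.$$
Then some $x_i$ is a zero of a nonzero integer polynomial $g$ with $\deg g\leq c$ and $\log|g|\leq cH_i/Q$.
\end{lemma}

\begin{proof}
Use $m$ blocks of variables $y_i$, giving weight $H_i$ to those of the $i$-th block. Put $x:=(x_i)$ and $z:=(z_i)$. Let $1/\sigma$ be a positive integer, and set $\theta:=\sigma/(8Bds)$ and $\rho:=(\theta/(2dmB^2))^s$. As $m>s$, we can fix $\sigma$, computably, so that $(B^2\sigma)^m\leq\rho/2$. Choose $D>0$ so that all $k_i:=\sigma D/H_i$ are integers, and put $d_i:=D/H_i$.

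Let $V$ be the space of rational polynomials of degree less than $d_i$ in each variable of block $i$, and let $J:=\dim V$. The total degrees in $V$, and $\log J$, are at most $cD/Q$. For a monomial $y^a\in V$, the vector $(\log|x^a|_w)_{w\in S}$ lies in a fixed cube of side $2dmB^2D$. So there is a set $I$ of at least $\rho J$ exponents on which each coordinate of this vector varies by at most $\theta D$.

Let $W$ be spanned by those products of a monomial and some $R_i^{k_i}$ that lie in $V$. The quotient $V/W$ is a tensor product over the blocks, so
$$\dim V/W\leq\prod_i\big(d_i^{n_i}-(d_i-Bk_i)^{n_i}\big)\leq(B^2\sigma)^mJ\leq\rho J/2.$$
Choose a basis of $W$ among these products, whose coefficients are at most $e^{BD/Q}$. To be supported on $I$ imposes at most $(1-\rho)J$ linear conditions on at least $(1-\rho/2)J$ unknowns. Siegel's lemma gives a nonzero integer polynomial $f\in W$, supported on $I$, with $\log|f|\leq cD/Q$. Its index at $z$ is at least $\sigma D$.

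We claim that its index at $x$ is at least $\sigma D/2$. Let $\alpha$ have smaller weight, and put $\phi:=y^\alpha\partial^\alpha f/\alpha!=\sum_{a\in I}\phi_ay^a$. The $\phi_a$ are integers with $\sum|\phi_a|\leq e^{cD/Q}$, and $\phi$ has index at least $\sigma D/2$ at $z$. Fix $a_0\in I$. Then $\xi:=\phi(x)/x^{a_0}$ is an $S$-integer with $\log|\xi|_w\leq\theta D+cD/Q$ for $w\in S$. At $v$, write $x=z(1+t)$ coordinatewise, so that
$$\phi(x)=\sum_\beta t^\beta\sum_{a\in I}\phi_a\binom a\beta z^a.$$
The inner sum vanishes unless $\beta$ has weight at least $\sigma D/2$, and in that case $|t^\beta|_v\leq e^{-\sigma D/(2B)}$. Also, $|z^a/x^a|_v$ and $\sum_\beta\binom a\beta$ are at most $e^{cD/Q}$. So the bound at $v$ improves by $\sigma D/(2B)$. If $\xi\neq0$, the product formula gives
$$0\leq-\sigma D/(2B)+ds(\theta D+cD/Q),$$
which is false for large $Q$. This proves the claim.

Since $\|f\|\leq cD$, Lemma~\ref{product} gives $g$ with $g(x)=0$ and $\|g\|\leq cH_i$ for each block $i$ that occurs in $g$. If blocks $i<i'$ both occurred, then $QH_i\leq H_{i'}\leq\|g\|\leq cH_i$, which is impossible. So $g$ involves a single block, and the stated bounds follow.
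\end{proof}

\subsection{Chains of relations}
A \emph{$(B,Q)$-relation} of \emph{rank} $n\leq B$ and \emph{level} $H\geq Q$ consists of $x\in(\OS)^n$ and a nonzero Laurent polynomial $P=\sum p_ay^a$ over $L$, with exponents in $[-B,B]^n$, such that:
\begin{itemize}
\item[(R1)] $P(x)=0$, and no proper nonempty subsum vanishes;
\item[(R2)] $h(x_j)\leq BH$ and $h(p_a)\leq BH/Q$ for all $j$ and $a$;
\item[(R3)] $h(x^{a-b})\geq H/B$ for some exponents $a,b$ of $P$.
\end{itemize}
There are no relations of rank $0$. A \emph{$(B,Q)$-chain} is a finite sequence of such relations with $Q$-spaced levels. It remains a chain if $B$ is increased or $Q$ is decreased.

\begin{lemma}\label{face}
Given a $(B,Q)$-relation with $Q$ large, there are $v\in S$ and independent $e_1,\dots,e_{n'}\in[-c,c]^n\cap\Z^n$, with $1\leq n'<n$, for which the following holds. The point $x':=(x^{e_1},\dots,x^{e_{n'}})$ satisfies the displayed hypotheses of Lemma~\ref{approx} at level $H$, for some $R$ and $z$, with $c$ in place of $B$.
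\end{lemma}

\begin{proof}
By (R3) there is $v\in S$ for which the linear form $\lambda(a):=\log|x^a|_v$ varies by at least $H/(Bs)$ on the exponents of $P$. Let $\mu$ be its maximum there, and let $I$ be the set of exponents with $\lambda(a)\geq\mu-\epsilon H$. If the differences of elements of $I$ spanned $\mathbb Q^n$, Cramer's rule would bound the whole variation by $c\epsilon H$. So for a computable $\epsilon>0$ they generate a lattice of rank $n'<n$. Choose a basis $e_j$ of it with entries bounded by $c$. Then
$$\sum_{a\in I}p_ay^a=y^{a_0}P'(y^{e_1},\dots,y^{e_{n'}})$$
for some $a_0\in\Z^n$ and a polynomial $P'$ of degree at most $c$.

Put $\Phi(t):=x^{a_0}P'(x'(1+t))$. As $P(x)=0$, we have $|\Phi(0)|_v\leq e^{\mu-\epsilon H+cH/Q}$. The coefficients of $\Phi$ in the variables $1+t_j$ are the $p_ax^a$ with $a\in I$. So some coefficient of $\Phi(t)$ has absolute value at least $e^{\mu-cH/Q}$. For large $Q$ this is at least $e^{\epsilon H/2}|\Phi(0)|_v$, and in particular $n'\geq1$.

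Substitute $t_j=\tau^{C^{j-1}}$, where $C:=1+\deg\Phi$. This gives a polynomial in $\tau$ of degree at most $c$ with the same nonzero coefficients. Expressing the coefficients in terms of the roots shows that it has a root with $|\tau|_v\leq e^{-H/c}$. Let $z:=x'(1+t)$ for this root, and let $R$ be the norm of $P'$ to $\mathbb Q$ with denominators cleared.
\end{proof}

\begin{lemma}\label{nochain}
There is a computable function $\psi$ such that no $(B,\psi(B))$-chain has length $s^2+1$.
\end{lemma}

\begin{proof}
All chains in this proof have length $s^2+1$. We claim that there is a computable $c_0(B)\geq B$ such that, for $Q\geq T\geq c_0(B)$, every $(B,Q)$-chain yields a $(T,Q)$-chain or a $(c_0(B),T)$-chain of smaller total rank.

Among the relations, $s+1$ share the same place in Lemma~\ref{face}. By Lemma~\ref{approx}, for one of them, say $(x,P)$ of level $H$, the point $x'$ is a zero of some $g$ with $\deg g\leq c$ and $\log|g|\leq cH/Q$. Replace $g$ by a minimal vanishing subsum, and take distinct exponents $a,b$ of $g$. If $h((x')^{a-b})\geq H/T$, then $(x',g)$ is a $(T,Q)$-relation of the same level and smaller rank.

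Otherwise $h(x^k)<H/T$ for some nonzero $k\in\Z^n$ with entries bounded by $c$. We may take $k$ primitive. After a monomial change of variables with exponents bounded by $c$, we then have $h(x_n)<H/T$. Substitute $x_n$ for $y_n$ in $P$ and collect terms. The new coefficients have height at most $cH/T$. The two exponents in (R3) now give a quotient of height at least $H/B-cH/T\geq H/(2B)$, so they remain distinct. Each collected coefficient therefore comes from a proper subsum and is nonzero, and (R1) persists. We obtain a $(c,T)$-relation of level $H$ and rank $n-1$. This proves the claim.

Now put $\psi_0:=1$ and
$$\psi_j(B):=\max\{T,\psi_{j-1}(T)\},\quad\text{where }T:=\max\{c_0(B),\psi_{j-1}(c_0(B))\}.$$
By induction on $j$, there is no $(B,\psi_j(B))$-chain of total rank at most $j$. Take $\psi(B):=\psi_{(s^2+1)B}(B)$.
\end{proof}

The last step is Thue's principle that large solutions bound the others, combined with a device from recursion theory: if they occur infinitely often, we can search for them.

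\begin{proof}[Proof of Proposition~\ref{kappa}]
Let $\ell(B)\leq s^2$ be the greatest length of a $(B,\psi(B))$-chain. Put $k:=\limsup_B\ell(B)$, and choose $B_0\geq2$ such that $\ell(B)\leq k$ for all $B\geq B_0$. We compute $\kappa$ from the two integers $k$ and $B_0$.

Given $n$, search for $B\geq\max\{n,B_0\}$ and a $(B,\psi(B))$-chain of length $k$. One exists, by the choice of $k$. Being a chain is decidable, since by Lindemann's theorem a height is never a positive rational number. Put $Q:=\psi(B)$, and let $H_k$ be the last level of the chain, or $1$ if $k=0$.

Let $x$ be a nondegenerate solution of~\eqref{unit}, and put $H:=\lceil\max_ih(x_i)\rceil$. If $H\geq2QH_k(1+\max_ih(a_i))$, then $x$ and $\sum a_iy_i-1$ form a $(B,Q)$-relation of level $H$ that extends the chain. This contradicts $\ell(B)\leq k$. So $\kappa(n):=2QH_k$ works.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} B.~Adamczewski and J.~Bell, \emph{On vanishing coefficients of algebraic power series over fields of positive characteristic}, Invent. Math. 187 (2012).

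\bibitem{BGM} J.~Bell, D.~Ghioca and R.~Moosa, \emph{Effective isotrivial Mordell-Lang in positive characteristic}, arXiv:2010.08579.

\bibitem{BBP} F.~Benoist, E.~Bouscaren and A.~Pillay, \emph{On function field Mordell-Lang: the semiabelian case and the socle theorem}, Proc. London Math. Soc. 116 (2018).

\bibitem{CZ} E.~Casanovas and M.~Ziegler, \emph{Stable theories with a new predicate}, J. Symbolic Logic 66 (2001).

\bibitem{CGSZ} P.~Corvaja, D.~Ghioca, T.~Scanlon and U.~Zannier, \emph{The dynamical Mordell-Lang conjecture for endomorphisms of semiabelian varieties defined over fields of positive characteristic}, arXiv:1802.05309.

\bibitem{De} J.~Denef, \emph{The Diophantine problem for polynomial rings of positive characteristic}, Logic Colloquium '78, North-Holland, 1979.

\bibitem{DM} H.~Derksen and D.~Masser, \emph{Linear equations over multiplicative groups, recurrences, and mixing I}, Proc. London Math. Soc. 104 (2012).

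\bibitem{Er} Yu.~Ershov, \emph{Fields with a solvable theory}, Soviet Math. Dokl. 8 (1967).

\bibitem{Fa} G.~Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. 133 (1991).

\bibitem{Gh} D.~Ghioca, \emph{The isotrivial case in the Mordell-Lang conjecture for semiabelian varieties defined over fields of positive characteristic}, arXiv:2401.07169.

\bibitem{GY} D.~Ghioca and S.~Yang, \emph{The Mordell-Lang conjecture for semiabelian varieties defined over fields of positive characteristic}, arXiv:2306.03420.

\bibitem{Hr} E.~Hrushovski, \emph{The Mordell-Lang conjecture for function fields}, J. Amer. Math. Soc. 9 (1996), 667--690.

\bibitem{MS} R.~Moosa and T.~Scanlon, \emph{$F$-structures and integral points on semiabelian varieties over finite fields}, Amer. J. Math. 126 (2004).

\bibitem{OAI} OpenAI, the effective truncated Vojta theorem: Theorem~A of reference~[5] in~\cite{Sk1}.

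\bibitem{Ro} A.~Robinson, \emph{Solution of a problem of Tarski}, Fund. Math. 47 (1959).

\bibitem{Vo} P.~Vojta, \emph{Integral points on subvarieties of semiabelian varieties, I}, Invent. Math. 126 (1996).

\bibitem{XY} J.~Xie and S.~Yang, \emph{On the dynamical Mordell-Lang conjecture in positive characteristic}, arXiv:2403.09181.

\bibitem{Sk1} \emph{Decidability of the Skolem problem from Vojta's conjecture}, arXiv:2612.25347.

\bibitem{Sk2} \emph{The Skolem problem in arbitrary order and positivity for simple recurrences}, arXiv:2612.33319.

\end{thebibliography}

\end{document}
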